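\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\title{One-third-unfriendly partitions of infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{txteq}{\begin{equation}\begin{minipage}[c]{0.8\textwidth}\em}
{\end{minipage}\end{equation}\ignorespacesafterend}

\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\ct}{\mathcal T}
\newcommand{\cx}{\mathcal X}
\newcommand{\nor}{\operatorname{nor}}
\newcommand{\sm}{\setminus}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\begin{abstract}
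We prove that the vertices of any graph can be divided into two classes so that each vertex of finite degree has at least a third of its neighbours in the other class, and each vertex of infinite degree has infinitely many neighbours there. The constant $1/3$ is optimal, already for countable graphs. More generally, proportions $\alpha,\beta>0$ can be guaranteed to the two classes in all graphs if and only if $\alpha+\beta+\min(\alpha,\beta)\le 1$.
\end{abstract}

\maketitle

\section{Introduction}

An optimal object in a finite graph cannot be improved by a local change. It is this property, rather than the size of the object, that one hopes to retain in an infinite graph. For matchings this can be done. Aharoni, Berger, Georgakopoulos and Spr\"ussel \cite{abgs} showed that a graph whose edge weights come from a finite set of rationals has a \emph{strongly maximal} matching, one that no finite exchange makes heavier. Their proof rests on duality, and the extension to hypergraphs with edges of bounded size that they conjectured has since been refuted \cite{hrs}.

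For maximum cuts no such duality is at hand, and even the weakest form of local optimality causes difficulties. A bipartition of the vertex set of a graph is called \emph{unfriendly} if the cut cannot be improved by moving a single vertex, that is, if no vertex has more neighbours in its own class than in the other. Every finite graph has an unfriendly partition, and by compactness so does every locally finite graph. Cowan and Emerson asked whether all graphs do. Shelah and Milner \cite{sm} found uncountable graphs that do not, which left the following, known as the Unfriendly Partition Conjecture:

\begin{conjecture}\label{upc}
Every countable graph has an unfriendly partition.
\end{conjecture}

Unfriendly partitions are known to exist in graphs with finitely many vertices of infinite degree \cite{amp}, in rayless graphs \cite{bdgs}, in line graphs \cite{kps}, in countable graphs containing no subdivision of an infinite clique \cite{berger}, and in countable graphs in which no ray contains both infinitely many vertices of finite degree and infinitely many of infinite degree \cite{ar}. The results that apply to all countable graphs use more classes. With three classes one can arrange that every vertex has at most half of its neighbours in its own class \cite{sm}, and Haslegrave \cite{haslegrave} showed, even for list colourings, that $k\ge3$ classes bring this proportion down to $1/(k-1)$. We are not aware of an earlier result that secures any positive proportion of neighbours in the other class by a bipartition of an arbitrary countable graph.

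Our aim is to determine exactly which proportions can be secured.

\begin{definition}
Let $\alpha,\beta>0$. A partition $(V_+,V_-)$ of the vertex set of a graph is called \emph{$(\alpha,\beta)$-unfriendly} if every vertex of finite degree $d$ in $V_+$ has at least $\alpha d$ neighbours in $V_-$, every vertex of finite degree $d$ in $V_-$ has at least $\beta d$ neighbours in $V_+$, and every vertex of infinite degree has infinitely many neighbours outside its own class.
\end{definition}

For countable graphs, $(\frac12,\frac12)$-unfriendly means the same as unfriendly. By an exchange argument going back to Lov\'asz \cite{lovasz}, and compactness, every locally finite graph has an $(\alpha,\beta)$-unfriendly partition whenever $\alpha+\beta\le1$. Our main result says that once infinite degrees are allowed, the smaller proportion has to be counted twice.

\begin{theorem}\label{main}
Let $\alpha,\beta>0$. If $\alpha+\beta+\min(\alpha,\beta)\le1$, then every graph has an $(\alpha,\beta)$-unfriendly partition. Otherwise there is a countable graph that has none.
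\end{theorem}

\begin{corollary}\label{third}
Every graph has a bipartition in which each vertex of finite degree has at least a third of its neighbours in the other class, and each vertex of infinite degree has infinitely many neighbours in the other class. No larger constant can take the place of $1/3$.
\end{corollary}

We obtain the first half of Theorem~\ref{main} from a version in which every vertex has its own demands.

\begin{theorem}\label{demands}
Let $G$ be a graph, and for every vertex $v$ of finite degree let $f_+(v),f_-(v)$ be non-negative integers such that
\begin{equation}\label{eq:degree}
d(v)\ \ge\ f_+(v)+f_-(v)+\min\bigl(f_+(v),f_-(v)\bigr)-2 .
\end{equation}
Then $V(G)$ has a partition $(V_+,V_-)$ in which every vertex $v\in V_s$ of finite degree has at least $f_s(v)$ neighbours in the other class, and every vertex of infinite degree has infinitely many.
\end{theorem}

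The second half follows from the fact that \eqref{eq:degree} is tight up to the additive constant:

\begin{theorem}\label{sharp}
For all integers $3\le p\le q$ there is a countable graph, all of whose finite degrees equal $2p+q-5$, for which the conclusion of Theorem~\ref{demands} fails with $f_+\equiv p$ and $f_-\equiv q$.
\end{theorem}

Thus Theorem~\ref{demands} gives every vertex of degree $d$ at least $\lceil d/3\rceil$ neighbours in the other class, and for $d=4,7,10,\dotsc$ not even one more can be guaranteed. The case $d=7$ shows that Conjecture~\ref{upc} does not hold as stated; Corollary~\ref{third} is the strongest proportional form of it that does.

For more classes we improve the proportion $1/(k-1)$ mentioned above, though not for lists. For $k=3$ we obtain $2/5$ in place of $1/2$.

\begin{corollary}\label{kclasses}
For every $k\ge2$, the vertices of any graph can be divided into $k$ classes so that each vertex of finite degree $d$ has at most $2d/(2k-1)$ neighbours in its own class, and each vertex of infinite degree has infinitely many neighbours outside its own class.
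\end{corollary}

Our results leave the following open.

\begin{problem}
Is Corollary~\ref{kclasses} best possible for $k\ge3$? Does every countable graph whose finite degrees are at most $6$ have an unfriendly partition?
\end{problem}

\section{Definitions}

Graphs are simple, and undefined terms are as in \cite{diestel}. The classes of a partition may be empty.

A \emph{colouring} of a set is a map from it to $\{+,-\}$, and $-s$ denotes the colour other than $s$. We identify the bipartitions of a vertex set with its colourings. Sets of colourings carry the product topology. For a colouring $c$ and a set $X$ of vertices, $c*X$ is the colouring that differs from $c$ precisely on $X$. We say that it arises by \emph{switching} $X$, and write $c*v$ for $c*\{v\}$.

Suppose that \emph{demands} $f_+,f_-$ are given on the vertices of finite degree of a graph $G$, and let $c$ be a colouring of a set $P\subseteq V(G)$. A vertex $v\in P$ of finite degree in $G$ is \emph{satisfied} by $c$ if it has at least $f_{c(v)}(v)$ neighbours in $P$ of colour $-c(v)$. A vertex $v\in P$ of infinite degree in $G$ is satisfied by $c$ if it has infinitely many such neighbours. We call $c$ \emph{self-sufficient} if it satisfies every vertex of $P$. So Theorem~\ref{demands} asks for a self-sufficient colouring of $V(G)$.

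By \emph{almost all} we mean all but finitely many.

\section{Strongly maximal colourings of locally finite graphs}

This section is devoted to our main tool. It concerns a locally finite graph in which certain vertices have to differ from infinitely many members of a prescribed set. The edges of the graph play no role in this requirement.

\begin{theorem}\label{tool}
Let $H$ be a countable locally finite graph, and let $(F,I)$ be a partition of $V(H)$. For every $w\in F$ let $g_+(w),g_-(w)$ be integers with $g_+(w)+g_-(w)\le d_H(w)+1$, and for every $v\in I$ let $N_v$ be an infinite subset of $V(H)$. Then there is a colouring $c$ of $V(H)$ such that
\begin{enumerate}
\item\label{tool:F} every $w\in F$ has at least $g_{c(w)}(w)$ neighbours of colour $-c(w)$, and
\item\label{tool:I} for every $v\in I$, infinitely many vertices of $N_v$ have colour $-c(v)$.
\end{enumerate}
\end{theorem}

Fix these data until the theorem is proved. By increasing $g_+$ we may assume that $g_+(w)+g_-(w)=d_H(w)+1$ for every $w\in F$. Consider the formal sum
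\[
\bigl|\{xy\in E(H) \mid c(x)\ne c(y)\}\bigr|+\sum_{w\in F,\ c(w)=+}\bigl(g_-(w)-g_+(w)\bigr).
\]
If $c$ and $c'$ differ in finitely many vertices, then only finitely many edges and vertices contribute differently to their sums. So the increase $\Delta(c,c')$ of the sum in passing from $c$ to $c'$ is a well-defined integer, and $\Delta(c,c'')=\Delta(c,c')+\Delta(c',c'')$.

Call $c$ \emph{$r$-maximal} if $\Delta(c,c*X)\le0$ for every $X\subseteq F$ with $|X|\le r$, and \emph{strongly maximal} if it is $r$-maximal for every $r\ge1$. Note that vertices of $I$ are not switched here.

\begin{lemma}\label{exists}
There is a strongly maximal colouring. Every $1$-maximal colouring has property \ref{tool:F} of Theorem~\ref{tool}.
\end{lemma}

\begin{proof}
Fix a colouring $c_0$. Given a finite set $K\subseteq F$, choose $c$ so as to maximise $\Delta(c_0,c)$ among the colourings that agree with $c_0$ outside $K$. Then $\Delta(c,c*X)\le0$ for all $X\subseteq K$. Each of these inequalities involves the colours of only finitely many vertices, so the first assertion follows by compactness.

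Suppose that $w\in F$ has colour $s$ in $c$, and has only $t\le g_s(w)-1$ neighbours of colour $-s$. Then
\[
\Delta(c,c*w)=d_H(w)-2t+g_s(w)-g_{-s}(w)=2g_s(w)-1-2t\ge1,
\]
so $c$ is not $1$-maximal.
\end{proof}

Aharoni, Milner and Prikry \cite{amp} observed that after one vertex of finite degree has been switched, strong maximality can be restored by finitely many further changes. Their number depends on the colouring, and this makes the observation useless in a limit. We get a uniform bound by giving up some of the maximality.

\begin{lemma}\label{repair}
Let $v\in I$, let $r\ge1$, and put $r':=(2d_H(v)+1)r$. For every $r'$-maximal colouring $c$ there is an $r$-maximal colouring that differs from $c$ in at most $r'$ vertices, and within $I$ precisely in $v$.
\end{lemma}

\begin{proof}
Let $D:=d_H(v)$. Start with $c*v$, and as long as the current colouring is not $r$-maximal, switch a set witnessing this. Suppose that $2D+1$ such steps can be made. Together they switch a set $X\subseteq F$ with $|X|\le r'$ and $\Delta(c*v,c*v*X)\ge2D+1$. Switching $v$ in any colouring changes the sum by at most $D$, and hence
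\[
\Delta(c,c*X)=\Delta(c,c*v)+\Delta(c*v,c*v*X)+\Delta(c*v*X,c*X)\ge1 .
\]
This contradicts the $r'$-maximality of $c$. So the process stops after at most $2D$ steps, and at most $2Dr+1\le r'$ vertices have been changed.
\end{proof}

Let $\Gamma$ be the group of finite subsets of $I$ under symmetric difference. The loss of maximality in Lemma~\ref{repair} does no harm as long as the vertices of $I$ are always switched in the same order:

\begin{lemma}\label{family}
There are integers $b_v$ $(v\in I)$ and a family $(c_A)_{A\in\Gamma}$ of $1$-maximal colourings such that, for all $A\in\Gamma$ and $v\in I$, the colourings $c_A$ and $c_{A\triangle\{v\}}$ differ in at most $b_v$ vertices, and within $I$ precisely in $v$.
\end{lemma}

\begin{proof}
Enumerate $I$ as a finite or infinite sequence $v_1,v_2,\dotsc$. Put $r_0:=1$ and $r_n:=(2d_H(v_n)+1)r_{n-1}$. By Lemma~\ref{repair} there is a map $T_n$ from the $r_n$-maximal to the $r_{n-1}$-maximal colourings that changes at most $r_n$ vertices, and within $I$ precisely $v_n$. Fix a strongly maximal colouring $c$. For $A=\{v_{n_1},\dots,v_{n_k}\}$ with $n_1<\dots<n_k$ let
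\[
c_A:=T_{n_1}(T_{n_2}(\dotsb T_{n_k}(c)\dotsb)).
\]
As the sequence $(r_n)$ is non-decreasing, $c_A$ is well defined and $1$-maximal. On $I$ it agrees with $c*A$. Both $c_A$ and $c_{A\triangle\{v_n\}}$ arise from $c_{A\sm\{v_1,\dots,v_n\}}$ by applying some of $T_1,\dots,T_n$, each at most once. So we may take $b_{v_n}:=2(r_1+\dots+r_n)$.
\end{proof}

The lemma provides a continuous action of $\Gamma$ on a compact space, to which we can apply the classical device of passing to a minimal invariant set.

\begin{proof}[Proof of Theorem~\ref{tool}]
Fix the numbers $b_v$ of Lemma~\ref{family}, and let $\cx$ be the set of all families $\xi=(\xi_A)_{A\in\Gamma}$ that have the properties stated there. A failure of any of these properties is witnessed by finitely many values $\xi_A(x)$. Hence $\cx$ is a non-empty closed subset of the compact space $\{+,-\}^{\Gamma\times V(H)}$. The group $\Gamma$ acts on $\cx$ by the homeomorphisms $(B\xi)_A:=\xi_{A\triangle B}$, and
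\begin{txteq}\label{eq:finitechange}
$(B\xi)_\emptyset$ differs from $\xi_\emptyset$ in finitely many vertices, and within $I$ precisely on $B$.
\end{txteq}

For $J\subseteq I$ let $\Gamma_J$ be the subgroup of those $B\in\Gamma$ that avoid $J$. Call a pair $(J,Z)$ \emph{admissible} if $Z$ is a non-empty closed $\Gamma_J$-invariant subset of $\cx$, and for every $\xi\in Z$ the colouring $\xi_\emptyset$ meets requirement \ref{tool:I} at all vertices of $J$. For instance, $(\emptyset,\cx)$ is admissible. Put $(J,Z)\le(J',Z')$ if $J\subseteq J'$ and $Z\supseteq Z'$. Given a chain of admissible pairs, the union of the first entries and the intersection of the second entries form an admissible pair, since $\cx$ is compact. By Zorn's lemma there is a maximal admissible pair $(J,Z)$.

For $v\in I\sm J$, a colour $s$ and a finite set $K\subseteq N_v$, let
\[
O(v,s,K):=\{\xi\in Z\mid \xi_\emptyset(x)=s\text{ for some }x\in N_v\sm K\}.
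\]
This set is open in $Z$, and we claim that it is dense in $Z$. If not, let $U$ be a non-empty open subset of $Z$ that avoids it. The set $Z\sm\bigcup_{B\in\Gamma_J}BU$ is a closed $\Gamma_J$-invariant proper subset of $Z$, so it is empty by the maximality of $(J,Z)$. By \eqref{eq:finitechange} it follows that for every $\xi\in Z$, almost all vertices of $N_v$ have colour $-s$ in $\xi_\emptyset$. Now let
\[
Z':=\{\xi\in Z\mid\xi_\emptyset(v)=s\}.
\]
This set is closed and $\Gamma_{J\cup\{v\}}$-invariant. It is non-empty, because for every $\xi\in Z$ it contains $\xi$ or $\{v\}\xi$. Thus $(J\cup\{v\},Z')$ is admissible, a contradiction.

There are only countably many sets $O(v,s,K)$, so by Baire's theorem some $\xi\in Z$ lies in all of them. Let $c:=\xi_\emptyset$. For $v\in I\sm J$ both colours occur infinitely often on $N_v$, and for $v\in J$ requirement \ref{tool:I} holds by admissibility. As $c$ is $1$-maximal, \ref{tool:F} holds by Lemma~\ref{exists}.
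\end{proof}

To apply Theorem~\ref{tool} to a graph $G$ with infinite degrees, we have to make $G$ locally finite without taking too many edges from any vertex of finite degree. Here is the simplest instance.

\begin{corollary}\label{nobiclique}
Let $t\ge1$, and let $G$ be a countable graph with no subgraph $K_{t,\aleph_0}$. If $d(w)\ge f_+(w)+f_-(w)+t-2$ for every vertex $w$ of finite degree, then $V(G)$ has a self-sufficient colouring. In particular, a countable graph with no $K_{2,\aleph_0}$ and no vertex of odd degree has an unfriendly partition.
\end{corollary}

\begin{proof}
Let $I=\{v_1,v_2,\dotsc\}$ be the set of vertices of infinite degree, and let $F:=V(G)\sm I$. Obtain $H$ from $G$ by deleting all edges inside $I$ and, for each $w\in F$, the edges to its first $t-1$ neighbours in $I$ (to all of them, if there are fewer). If $wv_n\in E(H)$, then $w$ is adjacent in $G$ to at least $t$ of $v_1,\dots,v_n$. For fixed $n$ there are only finitely many such $w$, so $H$ is locally finite. Now apply Theorem~\ref{tool} with $g_s:=f_s$ and $N_v:=N_G(v)$.
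\end{proof}

\section{Partitions with prescribed demands}

We now prove Theorem~\ref{demands} and its consequences. The obstacle in Corollary~\ref{nobiclique} is a finite set of vertices with infinitely many common neighbours. But if the finite set is large enough to meet a demand of each of these neighbours, then the obstacle is harmless: the complete bipartite graph in question satisfies its own vertices, and can be coloured once and for all. When no such configuration remains, we can make the graph locally finite by deleting fewer than $\min(f_+(w),f_-(w))$ edges at each vertex $w$ of finite degree. This is the origin of the third summand in \eqref{eq:degree}.

\begin{proof}[Proof of Theorem~\ref{demands}]
The union of a chain of self-sufficient colourings, ordered by extension, is self-sufficient. So there is a maximal self-sufficient colouring $c$; let $P$ be its domain. Suppose that $P\ne V(G)$.

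A vertex outside $P$ has only finitely many neighbours in $P$, since otherwise infinitely many of them would have the same colour and we could add it to $P$. Starting from any vertex outside $P$ and adding neighbours in $\omega$ rounds, we therefore find a non-empty countable set $W\subseteq V(G)\sm P$ with the following two properties. Every vertex of $W$ that has finite degree in $G$ has all its neighbours in $P\cup W$, and every other vertex of $W$ has infinitely many neighbours in $W$. Let $F$ be the set of vertices of the first kind, and let $I:=W\sm F$.

For $w\in F$ and a colour $s$, let $p_s(w)$ be the number of neighbours of $w$ in $P$ that have colour $-s$, and put
\[
g_s(w):=f_s(w)-p_s(w),\qquad \mu(w):=\min\bigl(g_+(w),g_-(w)\bigr).
\]
If $g_s(w)\le0$, we could extend $c$ by giving $w$ the colour $s$. Hence $\mu(w)\ge1$. We claim that
\begin{txteq}\label{eq:few}
for every finite $U\subseteq I$, only finitely many $w\in F$ have $\mu(w)$ or more neighbours in $U$.
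\end{txteq}
Otherwise there are an infinite set $Y\subseteq F$, a set $U'\subseteq U$ and a colour $s$ such that $N_G(w)\cap U=U'$ and $|U'|\ge g_s(w)$ for all $w\in Y$. Colour $Y$ with $s$ and $U'$ with $-s$. Then each $w\in Y$ has at least $p_s(w)+g_s(w)=f_s(w)$ neighbours of the other colour, and each vertex of $U'$ has infinitely many. This contradicts the maximality of $c$ and proves \eqref{eq:few}.

Enumerate $I$ as $v_1,v_2,\dotsc$. Obtain $H$ from $G[W]$ by deleting all edges inside $I$ and, for each $w\in F$, the edges to its first $\mu(w)-1$ neighbours in $I$ (to all of them, if there are fewer). If $wv_n\in E(H)$, then $w\in F$, and $w$ is adjacent in $G$ to at least $\mu(w)$ of $v_1,\dots,v_n$. So $H$ is locally finite by \eqref{eq:few}. Since $\mu(w)\le\min(f_+(w),f_-(w))$, condition \eqref{eq:degree} gives
\[
d_H(w)\ \ge\ d_G(w)-p_+(w)-p_-(w)-\mu(w)+1\ \ge\ g_+(w)+g_-(w)-1
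\]
for every $w\in F$. We may thus apply Theorem~\ref{tool} with $N_v:=N_G(v)\cap W$. The resulting colouring of $W$, together with $c$, is a self-sufficient colouring of $P\cup W$. This contradicts the maximality of $c$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{main}]
By symmetry we may assume that $\alpha\le\beta$, so $2\alpha+\beta\le1$. For a vertex of finite degree $d$ put $f_+:=\lceil\alpha d\rceil$ and $f_-:=\lceil\beta d\rceil$. Then $f_+\le f_-$ and $2f_++f_-<(2\alpha+\beta)d+3\le d+3$. Hence \eqref{eq:degree} holds, and Theorem~\ref{demands} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kclasses}]
Let $\lambda_0:=3$ and $\lambda_i:=2$ for $1\le i\le k-2$, so that $\sum_i\lambda_i=2k-1$. Following \cite{lovasz}, we first find a partition $(V_0,\dots,V_{k-2})$ of $V(G)$ in which all vertices of infinite degree lie in $V_0$, and every $w\in V_i$ of finite degree has at most $\lambda_id(w)/(2k-1)$ neighbours in $V_i$.

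By compactness it is enough to achieve the latter for the vertices of a finite set $K$ of vertices of finite degree. Put all other vertices into $V_0$, and distribute $K$ so as to minimise $\sum_ie_i/\lambda_i$, where $e_i$ counts the edges inside $V_i$ that meet $K$. Then every $w\in K$ lies in a class $V_i$ for which $|N(w)\cap V_i|/\lambda_i$ is smallest, and this quotient is at most $d(w)/(2k-1)$.

Now split $V_0$ by a $(\frac13,\frac13)$-unfriendly partition of $G[V_0]$. In the resulting partition into $k$ classes, a vertex of finite degree $d$ has at most $2d/(2k-1)$ neighbours in its own class. A vertex of infinite degree either has infinite degree in $G[V_0]$ or has infinitely many neighbours outside $V_0$. In both cases it has infinitely many neighbours outside its own class.
\end{proof}

\section{The case of larger demands}

It remains to prove Theorem~\ref{sharp} and the second assertion of Theorem~\ref{main}. The former implies the latter. Indeed, let $\alpha\le\beta$ and $2\alpha+\beta>1$. For large $n$, the numbers $p:=\lceil\alpha n\rceil$ and $q:=\lceil\beta n\rceil$ satisfy $3\le p\le q$ and $2p+q-5\ge n$. So an $(\alpha,\beta)$-unfriendly partition of the graph in Theorem~\ref{sharp} would meet the demands $p$ and $q$.

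From now on fix $3\le p\le q$ and the demands $f_+\equiv p$, $f_-\equiv q$. Put
\[
a:=p-2,\qquad b:=q-2,\qquad d:=2p+q-5=2a+b+1 .
\]

The idea is as follows. The essential vertices of infinite degree are arranged in finite sets $S_{n,i}$, in levels $n=1,2,\dotsc$ and two columns $i=1,2$. For each $j$, finitely many vertices of degree $d$ carry out a computation that scans the levels $j-1,j-2,\dots,1$. At each level it can either \emph{read} a column or \emph{impose} a colour on it, which means that all its vertices adjacent to $S_{n,i}$ are forced to take that colour. We shall arrange that, however the columns are coloured, some vertex has its own colour imposed on it by almost all the computations. Since a computation can learn only approximately how many vertices of $S_{n,i}$ have each colour, it has to depend continuously on these proportions. We first describe the computation and then turn it into a graph.

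Let $Q:=[0,1]^4$, with the maximum metric. The coordinates of $z\in Q$ are denoted, in this order, by $z(1,+),z(1,-),z(2,+),z(2,-)$. The coordinates $(i,+)$ and $(i,-)$ form \emph{half $i$}, and $z(i,s)$ will measure the evidence that colour $s$ occurs in column $i$. A \emph{corner} is a $0$--$1$ vector that has a $1$ in each half; there are nine of them. Writing $*$ for an arbitrary entry from $[0,1]$, let
\begin{align*}
L_{1,+}&:=\{(1,*,1,0)\}\cup\{(1,1,1,1)\}, & L_{1,-}&:=\{(*,1,0,1)\},\\
L_{2,+}&:=\{(0,1,1,*)\}, & L_{2,-}&:=\{(1,0,*,1)\}.
\end{align*}
These sets encode the folklore strategy for two players who guess the colours of their hats: one bets that the colours agree, and the other that they differ. By inspection,
\begin{enumerate}
\item\label{L:apart} the four sets have pairwise distance $1$, and every corner lies in one of them;
\item\label{L:one} $z(i,s)=1$ for every $z\in L_{i,s}$;
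\item\label{L:segment} if $e'\le e$ are corners that agree outside half $i$, and $e'\in L_{i,s}$, then every $z$ with $e'\le z\le e$ lies in $L_{i,s}$.
\end{enumerate}

Let $K_{i,s}$ be the set of points of $Q$ at distance at most $\frac18$ from $L_{i,s}$. Let $\delta_i(z)$ be the distance of $z$ from $L_{i,+}\cup L_{i,-}$, and put $R_i:=\{z\in Q\mid\delta_i(z)\ge\frac14\}$. For each $i$ the sets $K_{i,+}$, $K_{i,-}$ and $R_i$ are closed and pairwise disjoint. The computation will impose $s$ on column $i$ while its state is in $K_{i,s}$, and it will read column $i$ while its state is in $R_i$.

Fix continuous functions $\rho_i\colon Q\to[0,1]$ that vanish where $\delta_i\le\frac12$ and equal $1$ where $\delta_i\ge\frac34$. Define a continuous map $\Phi\colon Q\times Q\to Q$ by
\[
\Phi(z,x)(i,s):=\min\bigl(1,\ 2z(i,s)+\rho_i(z)\,x(i,s)\bigr).
\]
Given points $x_1,x_2,\dotsc$ of $Q$, the states of the $j$th computation are
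\begin{equation}\label{eq:run}
z^j_j:=(0,0,0,0),\qquad z^j_n:=\Phi(z^j_{n+1},x_n)\quad(1\le n<j).
\end{equation}

\begin{lemma}\label{dynamics}
Suppose that $x_n(i,+)+x_n(i,-)=1$ for all $n$ and $i$. Then there are $n$, $i$ and $s$ such that $x_n(i,s)>0$, and $z^j_{n+1}\in K_{i,s}$ for almost all $j$.
\end{lemma}

\begin{proof}
Call a coordinate $\kappa$ \emph{heavy} if $\sum_l2^lx_l(\kappa)=\infty$, and \emph{light} otherwise. Each half contains a heavy coordinate, so the indicator vector $e$ of the heavy coordinates is a corner. Let $e\in L_{i,s}$. By \ref{L:one} the coordinate $(i,s)$ is heavy, so $x_n(i,s)>0$ for infinitely many $n$. It therefore suffices to show that for every large enough $n$ we have $z^j_n\in K_{i,s}$ for almost all $j$.

Let $n$ be so large that $\sum_{l\ge n}2^lx_l(\kappa)\le\frac18$ for every light $\kappa$. By \eqref{eq:run} we have $z^j_k(\kappa)\le\sum_{k\le l<j}2^{l-k}x_l(\kappa)$, and hence
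\begin{equation}\label{eq:light}
z^j_k(\kappa)\le\tfrac18\qquad\text{whenever $\kappa$ is light and $n\le k\le j$.}
\end{equation}
Choose $n=k_0<k_1<k_2<k_3$ so that for $t=0,1,2$ and every heavy $\kappa$
\begin{equation}\label{eq:heavy}
\sum_{k_t+3\le l<k_{t+1}}2^{\,l-k_t-3}\,x_l(\kappa)\ \ge\ 1 .
\end{equation}
Let $j\ge k_3+2$ and write $z_l$ for $z^j_l$. We show that $z_n\in K_{i,s}$.

Let $e_l$ be the indicator vector of the coordinates in which $z_l$ equals $1$. As $l$ decreases, no coordinate of $z_l$ decreases. Since $\rho_1$ and $\rho_2$ equal $1$ at the origin, we have $z_{j-1}=x_{j-1}$. This point has an entry of at least $\frac12$ in each half, so $e_l$ is a corner for every $l\le j-2$. Consequently $e_l$ changes at most twice as $l$ runs from $k_3$ down to $k_0$. So there are $t\in\{0,1,2\}$ and a corner $e'$ with $e_l=e'$ for all $k_t\le l\le k_{t+1}$. By \eqref{eq:light} we have $e'\le e$.

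Let $e'\in L_{i',s'}$, and let $i''$ be the index other than $i'$. An entry of at least $\frac18$ becomes $1$ within three steps. Hence for $k_t+3\le l\le k_{t+1}$ the point $z_l$ is within $\frac18$ of $e'$, so that $\delta_{i''}(z_l)\ge\frac78$ by \ref{L:apart}, and $\rho_{i''}(z_l)=1$. By \eqref{eq:run} and \eqref{eq:heavy} it follows that $z_{k_t+3}(\kappa)=1$ for every heavy $\kappa$ in half $i''$. Thus $e'$ and $e$ agree outside half $i'$.

By \ref{L:segment}, every $z$ with $e'\le z\le e$ lies in $L_{i',s'}$. In particular $e$ does, and so $(i',s')=(i,s)$. Finally, $z_n\ge e'$, and by \eqref{eq:light} the entries of $z_n$ are at most $\frac18$ wherever $e$ vanishes. Therefore $z_n$ is within $\frac18$ of such a point $z$, and $z_n\in K_{i,s}$.
\end{proof}

Next we describe how vertices of degree $d$ can compute. That locally maximal cuts can simulate Boolean circuits is familiar from the complexity theory of local search \cite{sy}; we need the following simple version.

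Given a set of vertices called \emph{terminals}, a \emph{circuit} is a finite rooted tree with more than one vertex whose leaves are labelled by terminals. Its other vertices, the \emph{gates}, have exactly $d-1=2a+b$ children each, and leaves with the same parent have distinct labels. A colouring of the terminals assigns \emph{values} to some vertices of a circuit. The value of a leaf is the colour of its label. A gate has value $-$ if at least $a+b$ of its children have value $+$, it has value $+$ if at least $2a$ of its children have value $-$, and otherwise it has no value. The first two cases exclude each other, as $a\ge1$. The value of a circuit is that of its root.

The \emph{graph of} a family of circuits is obtained from disjoint copies of them by identifying every leaf with its label and joining all the roots to one new vertex. This graph is simple, and every gate has degree $d$ in it. Moreover,
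\begin{txteq}\label{eq:sound}
if a colouring of this graph satisfies all gates, then every gate that has a value is coloured with that value.
\end{txteq}
This follows by induction from the leaves. A gate with $a+b$ children of colour $+$ has at most $a+1<p$ neighbours of colour $-$, so it cannot have colour $+$. A gate with $2a$ children of colour $-$ has at most $b+1<q$ neighbours of colour $+$, so it cannot have colour $-$.

For the time being fix a set $M$ of $d-1$ terminals and a colour $s_0$, and consider only colourings of the terminals in which all of $M$ has colour $s_0$. A gate whose children are leaves labelled by the elements of $M$ has value $-s_0$, and a gate whose children are $d-1$ such gates has value $s_0$. So we have two \emph{constant} circuits $\oplus$ and $\ominus$, with values $+$ and $-$.

For circuits $\varphi$ and $\psi$, let $\nor(\varphi,\psi)$ be the circuit whose root has as its children the roots of $a$ copies of $\varphi$, of $a$ copies of $\psi$ and of $b$ copies of $\oplus$. It has value $-$ if one of $\varphi,\psi$ has value $+$, whether or not the other has a value, and it has value $+$ if both have value $-$.

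Let $(\varphi_h)_{h\in E}$ be a finite family of circuits. A \emph{pattern} is a partial map $\sigma$ from $E$ to $\{+,-\}$. It \emph{holds} under a colouring of the terminals if $\varphi_h$ has value $\sigma(h)$ for every $h$ in its domain. Two patterns \emph{clash} if they take opposite values at some $h$. The next lemma is the standard construction of a hazard-free circuit, cf.\ \cite{huffman}.

\begin{lemma}\label{separate}
Let $\ca$ and $\cb$ be sets of patterns such that every member of $\ca$ clashes with every member of $\cb$. Then there is a circuit, built by means of $\nor$ from the $\varphi_h$ and the constants, that has value $+$ whenever a member of $\ca$ holds and value $-$ whenever a member of $\cb$ holds.
\end{lemma}

\begin{proof}
Put $\neg\varphi:=\nor(\varphi,\varphi)$, $\varphi\vee\psi:=\neg\nor(\varphi,\psi)$ and $\varphi\wedge\psi:=\nor(\neg\varphi,\neg\psi)$. The empty conjunction is $\oplus$, and the empty disjunction is $\ominus$. For $\sigma\in\ca$ let $\psi_\sigma$ be the conjunction of the circuits $\varphi_h$ with $\sigma(h)=+$ and the circuits $\neg\varphi_h$ with $\sigma(h)=-$. It has value $+$ if $\sigma$ holds, and value $-$ if a pattern clashing with $\sigma$ holds. As $\ca$ is finite, we may form $\bigvee_{\sigma\in\ca}\psi_\sigma$, and this circuit is as required.
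\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
A \emph{test} is an ordered pair $(A,B)$ of disjoint closed subsets of $Q$. Its \emph{outcome} is $+$ at the points of $A$, it is $-$ at the points of $B$, and it is undefined elsewhere. A test \emph{separates} two points if it has opposite outcomes at them. The \emph{control tests} are
\[
C_i:=(K_{i,-},\ K_{i,+}\cup R_i)\quad\text{and}\quad C_i':=(K_{i,-}\cup R_i,\ K_{i,+})\qquad(i=1,2).
\]

We begin by choosing, from the bottom level upwards, the finite set $\ct_n$ of tests that will be applied to the states $z^j_n$. Let $\ct_1:=\emptyset$. Given $\ct_n$, there is an $\varepsilon_n\in(0,1]$ such that for all $z,z',x,x'\in Q$,
\begin{txteq}\label{eq:modulus}
if a test in $\ct_n$ separates $\Phi(z,x)$ from $\Phi(z',x')$, then either $z$ and $z'$ have distance at least $\varepsilon_n$, or there are $i$ and $s$ with $z,z'\in R_i$ and $|x(i,s)-x'(i,s)|\ge\varepsilon_n$.
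\end{txteq}
Indeed, otherwise take a counterexample for each of $\varepsilon_n=1,\frac12,\frac13,\dotsc$. Passing to a subsequence, we may assume that there is one test $(A,B)$ with $\Phi(z,x)\in A$ and $\Phi(z',x')\in B$ throughout, that $z$ and $z'$ tend to a common limit $\bar z$, and that $x$ and $x'$ tend to limits $\bar x$ and $\bar x'$. If $\rho_i(\bar z)\ne0$, then $\delta_i(\bar z)>\frac12$, so eventually $z,z'\in R_i$, and hence $\bar x$ and $\bar x'$ agree in half $i$. Therefore $\Phi(\bar z,\bar x)=\Phi(\bar z,\bar x')$. By continuity this point lies in $A\cap B$, a contradiction.

Cover $Q$ by finitely many closed sets of diameter less than $\varepsilon_n/2$. Let $\ct_{n+1}$ consist of all ordered pairs of disjoint sets from this cover, together with the four control tests. Then any two points at distance at least $\varepsilon_n$ are separated by a test in $\ct_{n+1}$.

For $n\ge1$ and $i=1,2$ let $S_{n,i}$ be a set of $\lceil a/\varepsilon_n\rceil$ new terminals, and put $S_n:=S_{n,1}\cup S_{n,2}$. For a colouring $\gamma$ of $S_n$ let $x^\gamma\in Q$ be the point whose coordinate $(i,s)$ is the proportion of vertices of $S_{n,i}$ that have colour $s$. A colouring of all the terminals thus determines a point $x_n$ for every $n$, and through \eqref{eq:run} it determines the points $z^j_n$.

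Fix $j\ge2$. For $n=j,j-1,\dots,1$ we construct circuits $\varphi^j_n(T)$, for $T\in\ct_n$, such that under every colouring of the terminals
\begin{txteq}\label{eq:correct}
if $T$ has an outcome at $z^j_n$, then this outcome is the value of $\varphi^j_n(T)$.
\end{txteq}
For $n=j$ constant circuits will do, since $z^j_j$ is the origin. Let $n<j$, and suppose that the circuits $\varphi^j_{n+1}(T)$ have been constructed. For $i=1,2$ and every set $Y\subseteq S_{n,i}$ of size $a$ we define a circuit $\theta^j_n(Y)$, called a \emph{reader}. The children of its root are $a$ leaves labelled by the elements of $Y$, the roots of $a$ copies of $\varphi^j_{n+1}(C_i)$, and the roots of $b$ copies of $\varphi^j_{n+1}(C_i')$. The tests $C_i$ and $C_i'$ both have outcome $-s$ on $K_{i,s}$. On $R_i$ their outcomes are $-$ and $+$, respectively. As $a+b\ge2a$, we obtain:
\begin{txteq}\label{eq:impose}
if $z^j_{n+1}\in K_{i,s}$, then $\theta^j_n(Y)$ has value $s$;
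\end{txteq}
\begin{txteq}\label{eq:read}
if $z^j_{n+1}\in R_i$ and all of $Y$ has colour $s$, then $\theta^j_n(Y)$ has value $-s$.
\end{txteq}

Consider the finite family formed by the circuits $\varphi^j_{n+1}(T)$ and $\theta^j_n(Y)$, indexed by the tests $T\in\ct_{n+1}$ and the sets $Y$. For $z\in Q$ and a colouring $\gamma$ of $S_n$ define a pattern $\sigma_{z,\gamma}$ as follows. To each $T$ it assigns the outcome of $T$ at $z$, if there is one. To $Y\subseteq S_{n,i}$ it assigns $-s$ if $z\in R_i$ and $\gamma$ gives all of $Y$ the colour $s$. Elsewhere it is undefined. By \eqref{eq:read} and the induction hypothesis, under any colouring of the terminals the pattern $\sigma_{z,\gamma}$ holds for $z=z^j_{n+1}$ and $\gamma$ the restriction of that colouring to $S_n$.

Now let $T=(A,B)\in\ct_n$, and put
\[
\ca:=\{\sigma_{z,\gamma}\mid\Phi(z,x^\gamma)\in A\},\qquad
\cb:=\{\sigma_{z,\gamma}\mid\Phi(z,x^\gamma)\in B\}.
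\]
Suppose that $\Phi(z,x^\gamma)\in A$ and $\Phi(z',x^{\gamma'})\in B$, and apply \eqref{eq:modulus}. In the first case a test in $\ct_{n+1}$ separates $z$ from $z'$. In the second case $z,z'\in R_i$, and the numbers of vertices of $S_{n,i}$ coloured $s$ by $\gamma$ and by $\gamma'$ differ by at least $a$. Then some $Y\subseteq S_{n,i}$ of size $a$ is coloured entirely with $s$ by one of $\gamma,\gamma'$ and entirely with $-s$ by the other. In both cases $\sigma_{z,\gamma}$ and $\sigma_{z',\gamma'}$ clash. So Lemma~\ref{separate} yields a circuit $\varphi^j_n(T)$ with property \eqref{eq:correct}. This completes the recursion.

Let $G(M,s_0)$ be the graph of the family of all readers $\theta^j_n(Y)$, for all $1\le n<j$ and all $Y$. It is countable. Every neighbour of a terminal $u\in S_{n,i}$ is the root of a copy of some reader $\theta^j_n(Y)$ with $u\in Y\subseteq S_{n,i}$, possibly lying inside a larger reader. A reader contains only readers with the same superscript $j$, and for each $j$ there are finitely many readers. So each $j>n$ contributes at least one, but only finitely many, of the neighbours of $u$. In particular $u$ has infinite degree. The same is true of the vertex joined to the roots, and of the vertices of $M$, since every reader $\theta^j_{j-1}(Y)$ contains a constant. All other vertices are gates.

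Suppose that a colouring of $G(M,s_0)$ gives all of $M$ the colour $s_0$ and satisfies all gates. Apply Lemma~\ref{dynamics} to the points $x_n$ it determines. We obtain $n$, $i$, $s$ and a vertex $u\in S_{n,i}$ of colour $s$ such that $z^j_{n+1}\in K_{i,s}$ for almost all $j$. By \eqref{eq:impose} and \eqref{eq:sound}, almost all neighbours of $u$ have colour $s$ as well. So $u$ is not satisfied.

It remains to remove the assumption on $M$. Let $M^*$ be a set of $2d-3$ vertices. For every $M\subseteq M^*$ of size $d-1$ and each colour $s_0$ take a copy of $G(M,s_0)$ that meets $M^*$ precisely in $M$, these copies being disjoint outside $M^*$. Their union $G$ is countable, and all its finite degrees equal $d$. Any colouring of $G$ gives some such set $M$ a single colour $s_0$, and therefore leaves a vertex of $G(M,s_0)-M$ unsatisfied. Thus $G$ is the required graph.
\end{proof}

\end{document}
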